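\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dep}{depth}
\DeclareMathOperator*{\minimize}{minimize}

\title{The oracle complexity of interior point methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An interior point method sees the feasible set through a barrier, which it evaluates at strictly feasible points.
Given a $\nu$-self-concordant barrier, path following minimizes a linear function to relative accuracy $\varepsilon$ in $O(\sqrt\nu\log(1/\varepsilon))$ Newton steps.
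We prove that no method can do better.
The matching lower bound holds in every dimension $d\ge\nu$, for randomized methods with unrestricted steps, and for an oracle that discloses the barrier on the whole Dikin ellipsoid.
Making $Q$ queries in parallel saves at most a factor of order $\log(2Q)$.
For deterministic methods and $\varepsilon\le1/\nu$ we also show that, in all dimensions above an absolute constant, the complexity is $\min\{d,\sqrt\nu\}\log(1/\varepsilon)$ up to one logarithmic factor.
The same ideas prove the optimality of the classical bounds for computing an analytic center and for the damped Newton method.
\end{abstract}

\noindent{\bf AMS subject classifications.} 90C51, 90C60, 90C25, 68Q17.

\tableofcontents

\section{Introduction}

This paper deals with constrained problems of the form
\begin{equation}\tag{P}\label{eq:P}
\boxed{\ \minimize_{z\in\R^d}\ \ip az\qquad\text{subject to}\quad z\in\cl K,\ }
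\end{equation}
where the open convex set $K$ is known to the solver only through a barrier $F$.
Interior point (IP) methods approximately minimize $\ip a\cdot+\mu F$ for decreasing values of $\mu>0$, and so approach a solution through strictly feasible points.

Following Karmarkar \cite{Kar} and Renegar \cite{Ren}, Nesterov and Nemirovskii \cite{NN} showed that, if $F$ is self-concordant with parameter $\nu$, then $O(\sqrt\nu)$ Newton steps halve the bound on the optimality gap.
Their method treats $F$ as a black box that returns gradients and Hessians.
The same count holds for proximal Newton steps when a convex nonsmooth term is added to the cost \cite{TKC}.
Better bounds for linear programs with many constraints, such as those of \cite{VA,LS}, come from reading the constraints and building a new barrier.
Whether a \emph{given} barrier can be used more efficiently has, to our knowledge, remained open.

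Similar questions accompany the extensions of IP methods to nonsmooth and nonconvex problems \cite{CCP,HY,DT,DT2,AD}.
Our starting point is the interior proximal gradient method of De Marchi and Themelis \cite{DT}.
Its inner solver uses the constraints only through a test of strict feasibility and through the value and gradient of the barrier term.
Those authors ask how many steps such a scheme needs, and what could be gained from higher-order steps, variable metrics or better rules for $\mu$.
They also suspect that strict feasibility is itself an obstacle.
We answer these questions for convex problems with self-concordant barriers, where the best upper bounds are available.
There, none of these devices improves on plain path following by more than a constant factor in the worst case.

The lower bounds for IP methods that we know of all restrict the way the method moves.
Nesterov and Todd \cite{NT} bound the number of \emph{short} steps by a Riemannian distance.
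Todd and Ye \cite{TY} obtain a bound of cube-root order for a class of long-step primal-dual methods.
Deza, Nematollahi and Terlaky \cite{DNT} and Allamigeon et al.\ \cite{ABGJ,AGV} construct central paths with many turns, which slow down every method that stays near the path.
These results concern explicit linear programs and say nothing about a method that leaves the path.

Bounds that apply to \emph{all} methods belong to the theory of oracle complexity \cite{NY}.
They are known for functions with Lipschitz derivatives \cite{GN,ASS} and for ball optimization oracles \cite{Ball}.
In those classes the natural local method is not optimal, because it can be accelerated.
We show that self-concordant barriers admit no such acceleration.

\subsection{Problem setting and proposed methodology}

The terms used below are defined in Sections \ref{sec:notation} and \ref{sec:concepts}.

\begin{ass}\label{ass:basic}
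In problem \eqref{eq:P}:
\begin{enumerate}[label=\textsc{a}\arabic*,nosep]
\item $K\subset\R^d$ is nonempty, bounded, open and convex, and $a\ne0$.
\item $F$ is a $\nu$-self-concordant barrier on $K$.
\item The solver is given $a$, $\nu$ and the analytic center $z^0=\arg\min F$. All further information comes from an oracle.
\end{enumerate}
\end{ass}

We borrow the plan of Nemirovski \cite{Nem}: constraints come into play one after another as the objective decreases, and the solver must find each of them before it can see the next.
Self-concordance works against this plan.
The Dikin ellipsoid lies in $K$, so the Hessian senses a constraint before it is reached, and $\nu$ limits how thin the ellipsoids can be.
As a heuristic, place $N$ orthogonal constraints in a ball, staggered by one Dikin radius.
They move the solution by about $N^{3/2}$ radii, while the ball is about $\sqrt\nu$ radii wide.
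This stops at $N\approx\nu^{1/3}$.

We use a simplex instead.
Among $N^2$ nonnegative coordinates of average size one, any $N$ can grow to size $N$, but no point makes most of them large.
Each hidden constraint pushes up one coordinate, chosen at random.
The barrier has parameter $O(N^2)$, and so $N\approx\sqrt\nu$.
Letting the simplex shrink like the square root of the objective makes the construction self-similar, which produces the factor $\log(1/\varepsilon)$.

\subsection{Contribution}

The main result is that, for $d\ge\nu$, the oracle complexity of \eqref{eq:P} is $\Theta(\sqrt\nu\log(1/\varepsilon))$, with no logarithmic gap (Theorem \ref{thm:main} and Corollary \ref{cor:tight}).
The lower bound allows randomization, derivatives of all orders, separating hyperplanes at infeasible points and, at the cost of a logarithm, parallel queries.
The hard instances are linear programs with a locally modified logarithmic barrier.
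Their difficulty is due entirely to strict feasibility (Remark \ref{rem:price}).

Running the construction backwards shows that the classical bounds for the centering phase and for the damped Newton method are optimal as well (Theorem \ref{thm:center}).

A second construction covers $d<\nu$.
It shows that, up to a logarithmic factor, the better of path following and the center of gravity method is optimal among deterministic methods (Theorem \ref{thm:lowdim}).
In particular, gains like those of \cite{VA,LS} are out of reach for a deterministic black-box method.

\subsection{Notation and known facts}\label{sec:notation}

We write $|\cdot|$ for the Euclidean norm, $e_j$ for the coordinate vectors and $[t]_+=\max\{t,0\}$.
Logarithms are natural and vector inequalities are componentwise.
The letter $C$ denotes a positive absolute constant, which may change between occurrences.
By $D^kF(z)[h]$ we mean the $k$-th derivative of $s\mapsto F(z+sh)$ at $0$, and we omit $z$ and $h$ when they are clear.

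Let $K$ be open and convex.
A function $F\in C^3(K)$ with positive definite Hessian is a \emph{$\nu$-self-concordant barrier}, or \emph{$\nu$-barrier}, if it tends to $\infty$ at the boundary of $K$ and
\[
|D^3F(z)[h]|\le2\|h\|_z^3,\qquad |DF(z)[h]|\le\sqrt\nu\,\|h\|_z,\qquad\text{where }\|h\|_z^2=D^2F(z)[h].
\]
The dual norm is $\|\cdot\|_z^*$, and the \emph{Dikin ellipsoid} is $\mathcal E(z)=\{z':\|z'-z\|_z<1\}$.
The first three facts below are in \cite[Ch.~4]{Nes}, and the last is \cite[Prop.~5.1.4]{NN}.
\begin{enumerate}[label=(F\arabic*),nosep]
\item\label{f:dikin} $\mathcal E(z)\subseteq K$, and $\|a\|^*_{z'}\ge(1-\|z'-z\|_z)\|a\|_z^*$ for $z'\in\mathcal E(z)$.
\item\label{f:semi} $DF(z)[z'-z]\le\nu$ for $z,z'\in K$. If $K$ is bounded, then $\|z-z^0\|_{z^0}\le\nu+2\sqrt\nu$ on $K$.
\item\label{f:newton} If $\lambda=\|\tau a+\nabla F(z)\|_z^*<1$, then the minimizer $z(\tau)$ of $\tau\ip a\cdot+F$ satisfies $\|z(\tau)-z\|_z\le\lambda/(1-\lambda)$.
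\item\label{f:cone} If $K$ is bounded, then $400\bigl(F(z/w)-2\nu\log w\bigr)$ is an $800\nu$-barrier on $\{(z,w):w>0,\ z/w\in K\}$.
\end{enumerate}
Injective affine substitutions preserve $\nu$-barriers.
We will verify self-concordance only up to constants, which is enough by the next observation.

\begin{lem}\label{lem:scale}
Let $\tilde F\in C^3(K)$ tend to $\infty$ at the boundary of $K$.
Suppose that for some $A,N\ge1$ and every $z\in K$ there is a norm $H=H(h)$ such that
\begin{equation}\label{eq:three}
H^2\le A\,D^2\tilde F,\qquad|D^3\tilde F|\le AH^3,\qquad|D\tilde F|\le ANH.
\end{equation}
Then $A^5\tilde F$ is an $A^8N^2$-barrier.
\end{lem}
\begin{proof}
We have $|D^3\tilde F|\le A^{5/2}(D^2\tilde F)^{3/2}$ and $(D\tilde F)^2\le A^3N^2D^2\tilde F$. Now multiply $\tilde F$ by $A^5$.
\end{proof}

\section{Oracle and accuracy concepts}\label{sec:concepts}

\begin{defin}[$\varepsilon$-optimality]
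Let $a^\star$ be the optimal value of \eqref{eq:P}.
A point $z\in\cl K$ is \emph{$\varepsilon$-optimal} if $\ip az-a^\star\le\varepsilon(\ip a{z^0}-a^\star)$.
\end{defin}

\begin{defin}[Barrier oracles]
At a query $z\in K$, the \emph{local oracle} returns the germ of $F$ at $z$, and the \emph{ellipsoidal oracle} returns the restriction of $F$ to $\mathcal E(z)$.
At a query $z\notin K$, both return an affine function that is positive on $K$ and nonpositive at $z$.
The choice of this function is part of the instance.
\end{defin}

The local oracle supplies all existing derivatives of $F$.
The ellipsoidal oracle is stronger, since it lets the solver minimize any subproblem exactly over the Dikin ellipsoid.

A \emph{method} works in rounds.
In each round it submits at most $Q$ points of $\R^d$, chosen in any way from the earlier answers and a random seed, and after $J$ rounds it outputs a point.
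It is \emph{sequential} if $Q=1$.
Computation between queries is free.

Our randomized bounds use instances indexed by a hidden string $\pi\in\{1,\dots,n\}^T$.
A query is assigned a depth, which measures how much of the string it can uncover.
Progress arguments of this kind go back to \cite{Nem}.

\begin{lem}[Expected progress]\label{lem:progress}
For each $\pi\in\{1,\dots,n\}^T$ let $\mathcal O_\pi$ be an oracle and let $\dep_\pi:\R^d\to\{0,\dots,T\}$.
Suppose the following for every $z$.
\begin{enumerate}[label=\textup{(\textsc{p}\arabic*)},nosep]
\item\label{p:local} If $\pi'$ agrees with $\pi$ in the first $\min\{T,\dep_\pi(z)+2\}$ entries, then $\dep_{\pi'}(z)=\dep_\pi(z)$ and $\mathcal O_{\pi'}(z)=\mathcal O_\pi(z)$.
\item\label{p:tail} If $k\ge0$ initial entries of $\pi$ are fixed and the others are independent and uniform, then $\mathbb P[\dep_\pi(z)\ge k+m+2]\le(2/3)^m$ for all integers $m\ge0$.
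\end{enumerate}
Then, for uniformly random $\pi$, the output of any method has expected depth at most $(J+1)(7+3\log Q)$.
\end{lem}
\begin{proof}
Fix the seed and count the output as round $J+1$.
Let $k_0=0$.
If $\bar k$ is the largest depth of a query in round $j$, let $k_j=\min\{T,\max\{k_{j-1},\bar k+2\}\}$.

By \ref{p:local} and induction on $j$, every $\pi'$ that agrees with $\pi$ in the first $k_j$ entries produces the same first $j$ rounds and the same $k_1,\dots,k_j$.
Hence, conditionally on $k_j$ and $\pi_1,\dots,\pi_{k_j}$, the queries of round $j+1$ are fixed and the other entries are independent and uniform.
By \ref{p:tail} and a union bound, $k_{j+1}-k_j\ge m+4$ has probability at most $Q(2/3)^m$.
Therefore
\[
\mathbb E[k_{j+1}-k_j]\le4+\sum_{m\ge1}\min\{1,Q(2/3)^m\}\le7+3\log Q.
\]
The depth of the output is at most $k_{J+1}$.
\end{proof}

\section{A barrier that conceals its constraints}\label{sec:barrier}

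\subsection{Construction outline}

Fix integers $N\ge4$ and $T\ge1$, and let $n=N^2$ and $q=1-1/N$.
The variable is $z=(x,t)\in\R^n\times\R$ and the objective is $t$.
For $i\ge0$ set
\[
u_i=q^i,\qquad t_i=u_i^2,\qquad\delta_i=t_i-t_{i+1},\qquad\kappa_i=\frac{u_i}{\delta_i},\qquad
\beta_i(t)=n\,\frac{t+u_iu_{i+1}}{u_i+u_{i+1}}.
\]
The increasing affine function $\beta_i$ is the chord of $n\sqrt t$ over $[t_{i+1},t_i]$, so $\beta_{i-1}(t_i)=\beta_i(t_i)=nu_i$.
The slope of $\beta_i$ exceeds that of $\beta_{i-1}$ by $n(1-q)/((1+q)u_i)$, which equals $\kappa_i$ because $n(1-q)^2=1$.
Thus
\begin{equation}\label{eq:beta}
\beta_i(t)=\beta_{i-1}(t)-\kappa_i(t_i-t).
\end{equation}

Given $\pi\in\{1,\dots,n\}^T$, define affine functions of $z$ by
\[
s^0=x,\qquad s^i=s^{i-1}-\kappa_i(t_i-t)\,e_{\pi_i}\quad(1\le i\le T),\qquad r=\beta_0(t)-\sum_{j=1}^nx_j.
\]
By \eqref{eq:beta},
\begin{equation}\label{eq:budget}
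r+\sum_{j=1}^ns^i_j=\beta_i(t)\qquad(0\le i\le T).
\end{equation}
The feasible set is the open polytope
\[
K_\pi=\{z:\ 0<t<2,\ \ r>0,\ \ s^0,\dots,s^T>0\}.
\]
The componentwise minimum of $s^0,\dots,s^T$ is
\[
s=x-\sum_{i=1}^T\kappa_i[t_i-t]_+\,e_{\pi_i}.
\]
So each section of $K_\pi$ at fixed $t$ is a simplex, and facet number $\pi_i$ of this simplex bends when $t$ crosses $t_i$.

The function $-\sum_j\log s_j$ does not reveal a bend in advance, but it is not smooth there.
We correct it near each bend.
Let $\rho$ be the convolution of $|\cdot|$ with an even $C^\infty$ probability density supported in $[-\frac14,\frac14]$.
Then $\rho$ is even and convex, $\rho\ge\rho(0)>0$, $|\rho'|\le1$, and $\rho(\sigma)\ge|\sigma|$ with equality for $|\sigma|\ge\frac14$.
For $1\le i\le T$ let
\[
y_i=\frac{s^{i-1}_{\pi_i}}{u_i},\qquad y_i'=\frac{s^i_{\pi_i}}{u_i},\qquad
\sigma_i=y_i-y_i'=\frac{t_i-t}{\delta_i},\qquad
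P_i=\frac{y_i+y_i'+\rho(\sigma_i)}2.
\]
Thus $P_i\ge\max\{y_i,y_i'\}$, with equality if $|\sigma_i|\ge\frac14$.
On $K_\pi$ define
\begin{equation}\label{eq:F}
\tilde F_\pi=-\sum_{j=1}^n\log s_j-\log r-n\log t-n\log(2-t)+\sum_{i=1}^T\log\frac{P_i}{\max\{y_i,y_i'\}}.
\end{equation}

\subsection{Well definedness}

The polytope has up to $n+T+3$ facets, but the barrier parameter does not depend on $T$.

\begin{lem}\label{lem:barrier}
There is an absolute constant $\Lambda\ge1$ such that $F_\pi=\Lambda\tilde F_\pi$ is a $C^\infty$ barrier on $K_\pi$ with parameter $CN^2$.
Moreover:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item\label{b:dikin} $\|h\|_z\ge N|h_t|/t$ for all $z=(x,t)\in K_\pi$ and $h=(h_x,h_t)$.
\item\label{b:center} The analytic center $z^0=(x^0,t^0)$ does not depend on $\pi$, and $1<t^0<2$. The infimum of $t$ on $K_\pi$ is $0$.
\end{enumerate}
\end{lem}
\begin{proof}
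The set $K_\pi$ is bounded and the last sum in \eqref{eq:F} is nonnegative, so $\tilde F_\pi\to\infty$ at the boundary.
We check \eqref{eq:three}.

Near a point where $|\sigma_i|>\frac14$ for all $i$, the function $\tilde F_\pi$ is a logarithmic barrier of affine functions, with weights at least one and total weight $3n+1$.
There \eqref{eq:three} holds with $H^2=D^2\tilde F_\pi$, and $H\ge N|h_t|/t$.

Otherwise $|\sigma_i|<\frac12$ for some $i$.
Since $\delta_0>\delta_1>\cdots$, we then have $t_{i+1}<t<t_{i-1}$ and $|\sigma_l|>\frac12$ for all $l\ne i$.
Drop the index $i$ from $y_i,y_i',\sigma_i,P_i$.
Near the point, $s_{\pi_i}=u_i\min\{y,y'\}$ and $s_j=s^i_j$ for $j\ne\pi_i$.
Hence $\tilde F_\pi=L+\log P-\log u_i$, where
\[
L=-\log y-\log y'-\sum_{j\ne\pi_i}\log s^i_j-\log r-n\log t-n\log(2-t).
\]
In particular $\tilde F_\pi$ is $C^\infty$.
With $H^2=D^2L$ we have $|DL|\le\sqrt{3n+2}\,H$ and $|D^3L|\le2H^3$.
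Set
\[
\alpha=\frac{Dy}y,\qquad\alpha'=\frac{Dy'}{y'},\qquad\zeta=D\sigma=-\frac{h_t}{\delta_i},\qquad
\vartheta=\frac{1+\rho'(\sigma)}2\in[0,1],
\]
and let $H_0^2=H^2-\alpha^2-\alpha'^2$.
From $t_i=\delta_i/(1-q^2)\le\frac47N\delta_i$ we get $t\le t_i+\delta_i/2\le N\delta_i$, and therefore
\begin{equation}\label{eq:zeta}
|\zeta|\le N|h_t|/t\le H_0.
\end{equation}

The derivatives of $P$ are
\[
DP=\vartheta y\alpha+(1-\vartheta)y'\alpha',\qquad D^2P=\tfrac12\rho''(\sigma)\zeta^2\ge0,\qquad D^3P=\tfrac12\rho'''(\sigma)\zeta^3.
\]
As $P\ge\max\{y,y'\}$, Jensen's inequality gives $(DP/P)^2\le\vartheta\alpha^2+(1-\vartheta)\alpha'^2\le H^2$.
As $P\ge\rho(0)/2$, we also have $|D^kP|/P\le CH^k$ for $k=2,3$.
Thus $|D\log P|\le H$ and $|D^3\log P|\le CH^3$, which gives the last two inequalities in \eqref{eq:three}.

For the first one, $D^2\log P\ge-(DP/P)^2$ yields
\begin{equation}\label{eq:hess}
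D^2\tilde F_\pi\ge H_0^2+(1-\vartheta)\alpha^2+\vartheta\alpha'^2.
\end{equation}
By symmetry assume $y\le y'$, so that $1-\vartheta\ge\frac12$.
It remains to bound $\alpha'^2$ by a multiple of the right-hand side of \eqref{eq:hess}.
Fix $c_0>0$ with $|\rho'|\le\frac12$ on $[-c_0,c_0]$.
If $y'\le c_0$, then $|\sigma|\le c_0$ and $\vartheta\ge\frac14$.
If $y'>c_0$, then $|\alpha'|=|y\alpha-\zeta|/y'\le|\alpha|+H_0/c_0$.
In both cases $H^2\le CD^2\tilde F_\pi$.
Lemma \ref{lem:scale} now applies, and \ref{b:dikin} follows from \eqref{eq:zeta} and \eqref{eq:hess}.

For $t\ge1$ we have $s=x$ and the last sum in \eqref{eq:F} vanishes.
There the gradient is zero exactly when
\[
x_1=\dots=x_n=\frac{\beta_0(t)}{n+1},\qquad\frac{n+1}{t+q}+\frac nt=\frac n{2-t}.
\]
The last equation has a root in $(1,2)$, and this gives the analytic center.
Finally, for $0<t<t_T$, the point with $s^T_j=\beta_T(t)/(n+1)$ for all $j$ is in $K_\pi$ by \eqref{eq:budget}.
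\end{proof}

\subsection{Information analysis}

Let $\mathcal O_\pi$ be the ellipsoidal oracle for $F_\pi$ that answers an infeasible query with the first nonpositive function in the list
\begin{equation}\label{eq:list}
t,\quad2-t,\quad r,\quad s^0_1,\dots,s^0_n,\quad\dots,\quad s^T_1,\dots,s^T_n.
\end{equation}
Let $\dep_\pi(z)$ be the largest $i\in\{1,\dots,T\}$ such that
\begin{equation}\label{eq:depth}
t\le t_i,\qquad r\ge0,\qquad s^0,\dots,s^i\ge0,
\end{equation}
and $0$ if there is none.
The indices satisfying \eqref{eq:depth} form an initial segment.

\begin{lem}\label{lem:info}
The oracles $\mathcal O_\pi$ and depths $\dep_\pi$ satisfy \ref{p:local} and \ref{p:tail}.
\end{lem}
\begin{proof}
For \ref{p:local}, let $k=\dep_\pi(z)$. We may assume $k+2<T$.
Condition \eqref{eq:depth} for $i\le k+1$ involves only $\pi_1,\dots,\pi_{k+1}$, so $\dep_{\pi'}(z)=k$.
If some function in \eqref{eq:list}, up to the components of $s^{k+1}$, is nonpositive at $z$, then both oracles return the first one.

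Otherwise $t>t_{k+1}$ by the maximality of $k$.
Then $s^l\ge s^{k+1}>0$ for all $l>k+1$, and $z$ is strictly feasible for both strings.
On the half-space $\{t>t_{k+2}\}$ we have $\sigma_l<-1$ for all $l>k+2$.
So on this half-space the set $K_\pi$ and the function $F_\pi$ depend only on $\pi_1,\dots,\pi_{k+2}$.
By Lemma \ref{lem:barrier}\ref{b:dikin}, every point of $\mathcal E(z)$ has last coordinate larger than $qt>t_{k+2}$.
Hence the two answers agree.

For \ref{p:tail}, the probability is zero unless $k+m+2\le T$, $t\le t_{k+m+2}$ and $r\ge0$.
Let $k<i\le k+m$, and condition on values of $\pi_1,\dots,\pi_{i-1}$ for which $s^{i-1}\ge0$.
By \eqref{eq:budget},
\[
\sum_{j=1}^ns^{i-1}_j\le\beta_{i-1}(t)\le\beta_{i-1}(t_i)=nu_i.
\]
On the other hand, $s^i\ge0$ requires
\[
s^{i-1}_{\pi_i}\ge\kappa_i(t_i-t)\ge\kappa_i(t_i-t_{i+2})=(1+q^2)u_i\ge\tfrac32u_i.
\]
At most $2n/3$ values of $\pi_i$ qualify.
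Multiplying these $m$ conditional probabilities proves the claim.
\end{proof}

\section{The complexity of the interior point framework}

\begin{thm}[Lower bound]\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $d,\nu\ge C$ and $0<\varepsilon\le\frac16$.
Suppose that a randomized method makes $J$ rounds of at most $Q$ queries to the ellipsoidal oracle.
If it returns an $\varepsilon$-optimal point with probability at least $\frac12$ on every instance satisfying Assumption \ref{ass:basic}, then
\[
J+1\ \ge\ \frac{\sqrt{\min\{d,\nu\}}\,\log(1/\varepsilon)}{C\log(2Q)}.
\]
\end{thm}
\begin{proof}
Let $N$ be the largest integer such that $N^2+1\le d$ and the parameter in Lemma \ref{lem:barrier} is at most $\nu-1$.
Then $N\ge4$ and $N\ge\sqrt{\min\{d,\nu\}}/C$.
If $d>N^2+1$, append further variables $z'$ with the $1$-barrier $-\log(1-|z'|^2)$.
The answers for the enlarged instance can be computed from those of $\mathcal O_\pi$, so it suffices to treat $d=N^2+1$.

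Take $T=\lfloor\frac12(N-1)\log\frac1{2\varepsilon}\rfloor$, so that $T\ge\frac1{10}N\log(1/\varepsilon)$.
Since $\log(1/q)\le1/(N-1)$, we have $t_T\ge2\varepsilon$.
By Lemma \ref{lem:barrier}\ref{b:center}, the input to the method does not depend on $\pi$, and an $\varepsilon$-optimal point lies in $\cl K_\pi$ and has $t<2\varepsilon$.
Such a point has depth $T$.
Lemmas \ref{lem:progress} and \ref{lem:info} give $T/2\le(J+1)(7+3\log Q)$.
\end{proof}

The usual estimate for path following is $O(\sqrt\nu\log(\nu/\varepsilon))$.
For completeness, we show that a closer count of the first steps removes $\nu$ from the logarithm.

\begin{prop}[Upper bound]\label{prop:upper}
For $0<\varepsilon\le\frac16$, path following finds an $\varepsilon$-optimal point with at most $C\sqrt\nu\log(1/\varepsilon)$ evaluations of $\nabla F$ and $\nabla^2F$, all at points of $K$.
\end{prop}
\begin{proof}
Start from $z^0$ and $\tau_0=0$.
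With $\gamma=5/36$, iterate
\[
\tau_{k+1}=\tau_k+\gamma/\|a\|^*_{z^k},\qquad
z^{k+1}=z^k-\nabla^2F(z^k)^{-1}\bigl(\tau_{k+1}a+\nabla F(z^k)\bigr).
\]
By \cite[\S4.2.4]{Nes}, the iterates stay in $K$ and satisfy
\begin{equation}\label{eq:classical}
\|\tau_ka+\nabla F(z^k)\|^*_{z^k}\le\tfrac19,\qquad
\tau_{k+1}\ge\Bigl(1+\frac\gamma{1/9+\sqrt\nu}\Bigr)\tau_k,\qquad
\ip a{z^k}-a^\star\le\frac{2\nu}{\tau_k}.
\end{equation}
For $\tau\in[\tau_k,\tau_{k+1}]$ we thus have $\|\tau a+\nabla F(z^k)\|^*_{z^k}\le\frac14$.
Facts \ref{f:newton} and \ref{f:dikin} give $\|a\|^*_{z(\tau)}\ge\frac23\|a\|^*_{z^k}$.

Along the central path, $\frac{d}{d\tau}\ip a{z(\tau)}=-(\|a\|^*_{z(\tau)})^2$.
Integrating and using the Cauchy--Schwarz inequality,
\[
\ip a{z^0}-a^\star\ \ge\ \frac{4\gamma^2}9\sum_{j<k}\frac1{\tau_{j+1}-\tau_j}\ \ge\ \frac{4\gamma^2k^2}{9\tau_k}.
\]
After $\lceil\sqrt\nu\rceil$ steps, the gap bound $2\nu/\tau_k$ is therefore at most $C(\ip a{z^0}-a^\star)$.
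From then on it decreases geometrically, at the rate given in \eqref{eq:classical}.
\end{proof}

\begin{cor}[Optimality of path following]\label{cor:tight}
For $d\ge\nu\ge C$ and $0<\varepsilon\le\frac16$, the sequential oracle complexity of finding an $\varepsilon$-optimal point is $\Theta(\sqrt\nu\log(1/\varepsilon))$, with absolute constants.
This holds for deterministic and for randomized methods, and for the second-order, local and ellipsoidal oracles.
\end{cor}

\begin{rem}[The price of strict feasibility]\label{rem:price}
As in \cite{DT}, one can write $K_\pi=\{z:c(z)<0\}$, here with the $n+3$ convex constraints $c=(-t,\,t-2,\,-r,\,-s)$.
The proof of Lemma \ref{lem:info} is unchanged if, at strictly feasible queries, the oracle also discloses every component of $c$ on the Dikin ellipsoid.
In contrast, a single evaluation of $c$ at the infeasible point $(0,\varepsilon)$ solves the problem, because $(-s(0,\varepsilon),\varepsilon)$ is $\varepsilon$-optimal.
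On these instances the whole cost comes from the restriction to strictly feasible evaluations.
\end{rem}

We turn to the preliminary phase of an IP method.
Here the solver receives an arbitrary point $\bar z\in K$ in place of $z^0$, and must find $z$ with $F(z)\le\min F+1$.
Two bounds are classical.
If $\bar z\in\omega z^0+(1-\omega)\cl K$, auxiliary path following takes $O(\sqrt\nu\log(\nu/\omega))$ steps \cite[\S3.2]{NN}.
If $F(\bar z)-\min F\le\Delta$, the damped Newton method takes $O(\Delta)$ steps on any self-concordant function \cite[\S4.1.5]{Nes}.

\begin{thm}[Centering and the damped Newton method]\label{thm:center}
Consider sequential randomized methods that use the ellipsoidal oracle and, on every instance of the given class, find $z$ with $F(z)\le\min F+1$ with probability at least $\frac12$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item For $d\ge\nu\ge C$ and $0<\omega\le\nu^{-2}$, the class with $\bar z\in\omega z^0+(1-\omega)\cl K$ requires $\sqrt\nu\log(1/\omega)/C$ queries.
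\item For $d\ge17$ and $\Delta\ge C$, the class with $F(\bar z)-\min F\le\Delta$ requires $\Delta/C$ queries, even if $\nu\le C$.
\end{enumerate}
\end{thm}
\begin{proof}
We use $F_\pi$ with $T\ge N$, written in the coordinates $(s^T,t)$, and read the string in the order $\pi_T,\pi_{T-1},\dots$.
In these coordinates
\[
r=\beta_T(t)-\sum_js^T_j,\qquad s^{i-1}=s^i-\kappa_i(t-t_i)e_{\pi_i},\qquad s=s^T-\sum_i\kappa_i[t-t_i]_+e_{\pi_i}.
\]
With $u=u_{T+1}$, the starting point $\bar z$ has $t=u^2$ and $s^T_j=r=nu/(n+1)$ for all $j$.
It does not depend on $\pi$.
The oracle scans $s^T,s^{T-1},\dots,s^0$ in this order.
The depth is the largest $k\in\{1,\dots,T\}$ such that $t\ge t_{T+1-k}$, $r\ge0$ and $s^T,\dots,s^{T-k}\ge0$, and $0$ if there is none.
Extra dimensions are added as before.

Property \ref{p:local} follows as in Lemma \ref{lem:info}.
Indeed, let the query have depth $k<T-2$, and suppose that it passes all tests up to $s^{T-k-1}>0$.
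Then $t<t_{T-k}$, so the query is strictly feasible.
Its Dikin ellipsoid lies in $\{t<t_{T-k-1}\}$, where the set and the barrier depend only on $\pi_T,\dots,\pi_{T-k-1}$.

For \ref{p:tail}, suppose that $s^i\ge0$, $r\ge0$ and $t\ge t_{i-2}$.
By \eqref{eq:budget}, the fraction of values of $\pi_i$ that give $s^{i-1}\ge0$ is at most $\beta_i(t)/(n\kappa_i(t-t_i))$.
This ratio decreases with $t$, and at $t=t_{i-2}$ it equals
\[
\frac{1+q^5}{(1+q)(1+q^2)}\le\frac23.
\]
We apply this for $i=T-k,\dots,T-k-m+1$ and multiply.

Next, \eqref{eq:budget} and the inequality of arithmetic and geometric means give
\[
\tilde F_\pi\ge\phi(t):=-(n+1)\log\frac{\beta_0(t)}{n+1}-n\log\bigl(t(2-t)\bigr),
\]
and equality is attained at $t=1$.
For $t\le\frac12$ we have $\phi(t)-\phi(1)\ge n\log\frac43>1$.
A successful output therefore has $t>\frac12>t_N$, and its depth is at least $T+1-N$.
Lemma \ref{lem:progress} yields
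\begin{equation}\label{eq:rev}
14(J+1)\ge T+1-N.
\end{equation}

For (ii), take $N=4$.
Then $\phi\ge-C$ and $\tilde F_\pi(\bar z)\le C+C\log(1/u)\le CT$.
So $T$ can be taken proportional to $\Delta$ in \eqref{eq:rev}.

For (i), take $N$ as in Theorem \ref{thm:main}; we may assume $6n\le\nu$.
The inclusion for $\bar z$ means that $l(\bar z)\ge\omega\,l(z^0)$ for every function $l$ in \eqref{eq:list}.
For $l=t$ and $l=2-t$ this holds if $\omega\le u^2/2$.
The other functions satisfy $l(\bar z)\ge u/2$ and $l(z^0)\le\max_i\beta_i(2)\le3n/u$.
Thus $t_{T+1}\ge6n\omega$ suffices.
The largest such $T$ has $t_{T+2}<6n\omega\le\sqrt\omega$, so $T+2\ge\frac14(N-1)\log(1/\omega)$.
Since $\log(1/\omega)\ge2\log\nu$ is large, \eqref{eq:rev} gives the claim.
\end{proof}

Part (ii) is consistent with the bound of order $\sqrt\Delta$ in \cite{DN}.
That bound also involves the logarithm of the size of the initial sublevel set, which is exponentially large in $\Delta$ here.

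\section{Problems of low dimension}

By \ref{f:dikin} and \ref{f:semi}, the center of gravity method \cite{NY} solves \eqref{eq:P} with $O(d\log(\nu/\varepsilon))$ queries.
This beats path following when $d$ is well below $\sqrt\nu$.
We now show that deterministic methods gain essentially nothing more from a low dimension.

There is no room for $N^2$ coordinates, so we hide directions instead, choosing them orthogonal to the queries as in \cite{NY}.
The feasible set looks like a round ball at the queries.
Along each hidden direction, however, its defining function grows only linearly, which leaves the room that the simplex provided before.

\subsection{A single stage}

Let $N\ge2$, $n\ge2N$ and $R=169N^2$.
Fix an even $C^\infty$ function $m$ with $m(y)\ge\max\{1,|y|\}$, equal to $1$ for $|y|\le\frac12$ and to $|y|$ for $|y|\ge2$.
Define $\eta$ by $\eta''=2/m^2$ and $\eta(0)=\eta'(0)=0$.
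Then $\eta(y)=y^2$ for $|y|\le\frac12$, and $|y|-\frac14\le\eta(y)\le4|y|$ for all $y$.
Fix also a nonnegative $\varphi\in C^\infty(0,\infty)$ with $\varphi(u)=-\log u$ for $u\le\frac12$ and $\varphi(u)=0$ for $u\ge2$.

Given an orthonormal frame $v=(v_1,\dots,v_N)$ in $\R^n$ and $(\xi,\theta)\in\R^n\times\R$, set
\[
y_i=\ip{v_i}\xi,\qquad
G=|\xi|^2+\sum_{i=1}^N\bigl(\eta(y_i)-y_i^2\bigr),\qquad
b_i=y_i-\theta+3(N+i).
\]
The function $G$ is convex and nonnegative. Define
\begin{gather*}
\Omega_v=\{G<R,\ \ \theta^2<R,\ \ b_1,\dots,b_N>0\},\qquad B=-R\log(R-G)-R\log(R-\theta^2),\\
\tilde\Phi_v=\Lambda_1B+\sum_{i=1}^N\varphi\bigl(b_i/m(y_i)\bigr).
\end{gather*}
The bounds on $\eta$ give three facts.
First, $|\xi|\le\varrho:=2R$ on $\Omega_v$.
Second, $\Omega_v$ contains the unit ball centered at $(\xi_v^\star,12N)$, where $\xi_v^\star=12N\sum_iv_i$.
Third, it contains the ball of radius $\frac12$ centered at the origin, and on that ball
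\begin{equation}\label{eq:round}
\tilde\Phi_v=-\Lambda_1R\bigl(\log(R-|\xi|^2)+\log(R-\theta^2)\bigr).
\end{equation}

\begin{lem}\label{lem:stage}
For a large absolute constant $\Lambda_1$, an absolute multiple $\Phi_v$ of $\tilde\Phi_v$ is a $\nu_0$-barrier on $\Omega_v$, with $\nu_0=CN^2$.
\end{lem}
\begin{proof}
Clearly $\tilde\Phi_v\to\infty$ at the boundary.
Write $m_i=m(y_i)$ and $\mu_i=Dy_i/m_i$, and note that $|m^{(k)}|\le Cm^{1-k}$ for $k\le3$.
Then $D^2G\ge2\sum_i\mu_i^2$ and $|D^3G|\le C\sum_i|\mu_i|^3\le C(D^2G)^{3/2}$.

Let $g$ be $G$ or $\theta^2$, and put $S=R-g\in(0,R]$, $A=R\,D^2g/S$ and $E=\sqrt R\,Dg/S$.
The first three derivatives of $-R\log S$ are
\[
\sqrt R\,E,\qquad A+E^2,\qquad R\,D^3g/S+(3AE+2E^3)/\sqrt R.
\]
Since $R/S\ge1$, we have $A\ge D^2g$ and $R|D^3g|/S\le CA^{3/2}$.
So $H_1^2=D^2B$ satisfies
\[
H_1^2\ge h_\theta^2+\sum_i\mu_i^2,\qquad|DB|\le CNH_1,\qquad|D^3B|\le CH_1^3.
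\]

Now consider the terms $\varphi(b_i/m_i)$. Those with $b_i>2m_i$ vanish near the point.

Let $I$ be the set of indices with $b_i<m_i/2$.
For $i\in I$ the term equals $-\log b_i+\log m_i$, and $|D^k\log m_i|\le C|\mu_i|^k$.

For the remaining indices, $m_i/2\le b_i\le2m_i$, and the $k$-th derivative of the term is at most $C(|\mu_i|+|h_\theta|/m_i)^k$ in absolute value.
These indices satisfy $|\theta-3(N+i)|\le b_i+|y_i|\le3m_i$.
As also $m_i\ge1$, the sum of their $m_i^{-2}$ is at most $C$.

It follows that $\tilde\Phi_v=\Lambda_1B-\sum_{i\in I}\log b_i+U$ near the point, where $|DU|\le C\sqrt NH_1$ and $|D^kU|\le CH_1^k$ for $k=2,3$.
For large $\Lambda_1$, \eqref{eq:three} holds with $H^2=H_1^2+\sum_{i\in I}(Db_i/b_i)^2$.
\end{proof}

\subsection{Chaining the stages}

Let $M=\Lambda_2N^4$, with $\Lambda_2$ a large absolute constant, and let $v^1,\dots,v^L$ be frames.
The variable is again $z=(x,t)\in\R^n\times\R$ and the objective is $t$.
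Stage $\ell$ has scales and a center given by
\[
\bar t_\ell=M^{-3(\ell-1)},\qquad\lambda_\ell=M^{-2(\ell-1)},\qquad p_1=0,\qquad p_{\ell+1}=p_\ell+\lambda_\ell\xi^\star_{v^\ell},
\]
and it uses the projective coordinates
\[
w_\ell=1+\frac t{\bar t_\ell},\qquad\xi_\ell=\frac{x-p_\ell}{\lambda_\ell w_\ell},\qquad\theta_\ell=\frac{12N}{w_\ell}.
\]
By \ref{f:cone}, $F_\ell=400(\Phi_{v^\ell}(\xi_\ell,\theta_\ell)-2\nu_0\log w_\ell)$ is a barrier with parameter $\nu_1=800\nu_0$ on the convex set $K_\ell=\{w_\ell>0,\ (\xi_\ell,\theta_\ell)\in\Omega_{v^\ell}\}$.

We record three inclusions.
First,
\begin{equation}\label{eq:in1}
(x,t)\in\cl K_\ell,\ t\ge0\quad\Longrightarrow\quad|x-p_\ell|\le\varrho\lambda_\ell(1+t/\bar t_\ell).
\end{equation}
If also $t\ge\bar t_\ell/2$, then $|x-p_{\ell+1}|\le5\varrho\lambda_\ell t/\bar t_\ell$, while $\lambda_{\ell+1}w_{\ell+1}\ge M\lambda_\ell t/\bar t_\ell$.
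Hence, for $\ell<L$,
\begin{equation}\label{eq:in2}
(x,t)\in\cl K_\ell,\ t\ge\bar t_\ell/2\quad\Longrightarrow\quad|(\xi_{\ell+1},\theta_{\ell+1})|\le6\varrho/M<\tfrac12,\ \text{ so }(x,t)\in K_{\ell+1}.
\end{equation}
Finally, the unit ball around $(\xi^\star_{v^\ell},12N)$ gives
\begin{equation}\label{eq:in3}
|x-p_{\ell+1}|\le\lambda_\ell/4,\ |t|\le\bar t_\ell/(8\varrho)\quad\Longrightarrow\quad(x,t)\in K_\ell.
\end{equation}

Fix a smooth $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$.
On the bounded convex set $K=\{0<t<6\}\cap K_1\cap\dots\cap K_L$ define
\[
\tilde F=F_1+\sum_{\ell=1}^{L-1}\chi(t/\bar t_\ell)\bigl(F_{\ell+1}-F_{\ell+1}(p_{\ell+1},\bar t_\ell)\bigr)-\Lambda_3N^2\log\bigl(t(6-t)\bigr).
\]

\begin{lem}\label{lem:chain}
For large absolute constants $\Lambda_2,\Lambda_3$, an absolute multiple $F$ of $\tilde F$ is a barrier on $K$ with parameter $CN^2$.
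Its analytic center is $(0,t^0)$ with $3<t^0<6$, and does not depend on the frames.
The infimum of $t$ on $K$ is $0$.
\end{lem}
\begin{proof}
Call stage $j$ \emph{active} at a point if $j=1$ or $t<\bar t_{j-1}/2$.
Suppose that a point of $\cl K$ with $t>0$ lies on the boundary of $K_j$.
By \eqref{eq:in2}, stage $j$ is active there.
All terms of $\tilde F$ are bounded below on $K$, so $\tilde F\to\infty$ at the boundary.

Fix $z\in K$, let $\ell$ be its last active stage, and put
\[
H^2=\sum_{j\le\ell}D^2F_j+\Lambda_3N^2\Bigl(\frac{h_t^2}{t^2}+\frac{h_t^2}{(6-t)^2}\Bigr).
\]
By \ref{f:dikin}, $H<1$ implies $z+h\in K_\ell$ and $|h_t|<t$.

\emph{The cutoff.}
The only other term that may be nonzero near $z$ is that of stage $\ell+1$, when $\bar t_\ell/2\le t\le\bar t_\ell$.
In this case \eqref{eq:in1}, applied to $z$ and $z+h$, gives $|h_x|\le5\varrho\lambda_\ell H$ for all $h$.
By \eqref{eq:in2} and $\lambda_{\ell+1}w_{\ell+1}\ge M\lambda_\ell/2$, the derivatives of $(\xi_{\ell+1},\theta_{\ell+1})$ of orders $k=0,\dots,3$ are at most $C(\varrho/M)H^k$.

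The function \eqref{eq:round} has derivatives of orders $1$ to $3$ bounded by $C$, and $|D^k\chi(t/\bar t_\ell)|\le C|h_t/t|^k$.
So the part of the term that comes from $\Phi$ has $k$-th derivative at most $C(\varrho/M)H^k$.
The part that comes from $\log w_{\ell+1}$ depends only on $t$, and has $k$-th derivative at most $CN^2|h_t/t|^k$.
For large $\Lambda_2$ and $\Lambda_3$ we obtain $D^2\tilde F\ge H^2/2$ and $|D^3\tilde F|\le CH^3$.

\emph{The parameter.}
The cutoff term, the terms $F_\ell$ and $F_{\ell-1}$, and the barrier in $t$ contribute at most $CNH$ to $|D\tilde F|$.
Let now $j\le\ell-2$ and $H<1$.
Both $z$ and $z+h$ have last coordinate in $(0,\bar t_{\ell-1})$.
By \eqref{eq:in1}, their $x$-components are within $2\varrho\lambda_{\ell-2}/M$ of $p_\ell$.
Also $|p_\ell-p_{j+1}|\le2\varrho\lambda_j/M^2$.
The two points $z\pm2^{\ell-j}\nu_1h$ therefore satisfy
\[
|x-p_{j+1}|\le C\varrho\nu_1\lambda_j/M,\qquad|t|\le C\nu_1\bar t_j/M^3.
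\]
As $\varrho\nu_1\le CN^4$, they lie in $K_j$ by \eqref{eq:in3} when $\Lambda_2$ is large.
Fact \ref{f:semi} gives $|DF_j|\le2^{j-\ell}$.
By homogeneity these terms contribute at most $H$ in total, and Lemma \ref{lem:scale} applies.

\emph{The center.}
Near a point $(0,t)$ with $t\ge3$, only the first stage is present and $\tilde\Phi_{v^1}$ is given by the expression \eqref{eq:round}, because $b_i\ge3$.
The gradient in $x$ vanishes there.
The derivative in $t$ is negative at $t=3$ and tends to $\infty$ as $t\to6$.
Finally, $(p_{L+1},t)\in K$ for all small $t>0$, by \eqref{eq:in3}.
\end{proof}

\begin{thm}[Lower bound in all dimensions]\label{thm:lowdim}
Let $d,\nu\ge C$, $0<\varepsilon\le\frac16$ and $N_*=\min\{d,\sqrt\nu\}$.
Every deterministic sequential method that uses the local oracle and finds an $\varepsilon$-optimal point on all instances satisfying Assumption \ref{ass:basic} needs at least
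\[
\frac{N_*}C\Bigl(1+\frac{\log(1/\varepsilon)}{\log N_*}\Bigr)
\]
queries in the worst case.
For $\varepsilon\le1/\nu$, this is within a factor $C\log N_*$ of the better of path following and the center of gravity method.
\end{thm}
\begin{proof}
Take $n=d-1$ and $N=\lfloor N_*/C\rfloor$, so that $n\ge2N$ and the parameter in Lemma \ref{lem:chain} is at most $\nu$.
Let $L$ be the largest integer with $\bar t_L\ge6\varepsilon$.
Then $L\ge(1+\log(1/\varepsilon)/\log N_*)/C$.
Suppose that the method makes at most $NL$ queries, counting its output as the last one, and split them into $L$ consecutive batches of at most $N$.

When batch $\ell$ begins, the frames $v^1,\dots,v^{\ell-1}$ have been fixed, and with them $p_\ell$.
After the $k$-th query $z$ of the batch, choose a unit vector $v^\ell_k$ orthogonal to $v^\ell_1,\dots,v^\ell_{k-1}$ and to $x'-p_\ell$ for each of the first $k$ queries $(x',t')$ of the batch.
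This is possible since $n\ge2N$.
In the coordinates of stage $\ell$, the point $z$ will then have $y_i=0$ for all $i\ge k$.
We answer as follows.
\begin{itemize}[nosep]
\item If $t\notin(0,6)$, or $z\notin K_j$ for some $j<\ell$, we separate $z$ from that set, which is already fixed.
\item Otherwise, if $\theta_\ell\ge3(N+k)$, then $b_k\le0$ and we return the affine function $w_\ell b_k$.
\item Otherwise $\theta_\ell<3(N+k)$. For $i>k$ we have $y_i=0$ and $b_i>3$ at $z$. So near $z$ the vectors $v^\ell_i$ with $i>k$ affect neither $G$ nor $\tilde\Phi_{v^\ell}$. If $z\notin K_\ell$, we separate it by a violated constraint $b_i$ with $i\le k$, or by the tangent plane of $G$. If $z\in K_\ell$, then $\theta_\ell<6N$ gives $t>\bar t_\ell$. The later stages therefore vanish near $z$, and $z\in K$ by \eqref{eq:in2}. We return the germ of $F$.
\end{itemize}
Each answer remains correct whatever admissible vectors are chosen later.
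Completing the frames arbitrarily, we obtain one instance consistent with the whole run.

Let the output be the $k$-th query of batch $\ell$.
If it lies in $\cl K$, then $b_k\ge0$ and $y_k=0$, so $\theta_\ell\le6N$.
Hence $t\ge\bar t_\ell\ge6\varepsilon>\varepsilon t^0$, and the output is not $\varepsilon$-optimal.
\end{proof}

\section{Conclusions}

For $d\ge\nu$, the number of steps that an IP method needs in the worst case is of exact order $\sqrt\nu\log(1/\varepsilon)$.
Long steps, higher derivatives, variable metrics, randomization and adaptive rules for the barrier parameter cannot lower this order while the barrier remains a black box.
A faster method must use more: the data that define the constraints, evaluations at infeasible points, or special properties of its barrier.

The results have limits.
They do not bound the cost of solving an explicitly given linear program, and they do not cover primal-dual methods with an oracle for the conjugate barrier.
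For $d<\nu$, a factor $\log N_*$ separates our deterministic bounds, and for randomized methods we only prove $\Omega(\sqrt d\log(1/\varepsilon))$.
Lastly, we have not analyzed the specific algorithm of \cite{DT} on nonconvex problems.

\end{document}
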